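\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Index Bounds Rule Out Junctions for Minimal Submanifolds\\ of Dimension Two and Three in Arbitrary Codimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
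\maketitle

{\bf Abstract :} {\it We prove that minimal submanifolds of dimension two or three with bounded volume and bounded Morse index cannot develop junctions in the varifold limit: if a tangent cone of the limit is a union of half-planes with a common boundary, then it is a union of whole planes. The codimension, the topology and the multiplicities are arbitrary. The same holds for the min-max varifolds of Almgren and Pitts. Their density is therefore an integer everywhere in dimension two, and outside a countable set in dimension three. The proof rests on a new stability inequality, which plays the role of Schoen's inequality in higher codimension.}

\medskip

\noindent{\bf Math. Class. 49Q05, 49Q20, 53A10, 58E12}

\section{Introduction}

In all that follows $M^m$ is either a closed smooth submanifold of $\R^Q$ or $\R^Q$ itself, $U$ is an open subset of $M^m$, and
\[
d\in\{2,3\}\ .
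\]
The codimension $m-d$ is arbitrary. Unless otherwise stated, varifolds are integral and $d$-dimensional, and ``plane'' means $d$-plane.

Let $V$ be stationary in $U$. For a smooth field $X$ tangent to $M^m$ and compactly supported in $U$, let $D^2\mbox{Area}(V)(X)$ be the second derivative at time $0$ of the area of $V$ along the flow of $X$. The {\it index} $\Ind(V)$ is the largest dimension of a space of such fields on which this quadratic form is negative definite, and $V$ is {\it stable} if $\Ind(V)=0$. If $V$ comes from a minimal immersion, possibly branched when $d=2$, then $\Ind(V)$ is at most the usual Morse index, because ambient fields are particular variations.

A {\it book} with {\it axis} $L$, where $L$ is a $(d-1)$-dimensional subspace of $\R^Q$, is a nonzero stationary cone of the form
\[
C=\sum_i q_i\,|H_i|\ ,\qquad H_i=L+\R_+v_i\ ,\qquad \sum_i q_i\,v_i=0\ .
\]
Here the $v_i$ are finitely many distinct unit vectors orthogonal to $L$ and the $q_i$ are positive integers. The $H_i$ are the {\it pages} and $N=\sum_iq_i$ is the {\it order} of $C$, so that the density on the axis is $N/2$. The book is {\it planar} if it is a sum of planes. We say that $V$ has a {\it junction} at a point if one of its tangent cones there is a non-planar book. Minimal immersions, branched minimal surfaces and locally area minimizing integral currents have no junction. Our first result is the following.

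\begin{Th}
\label{th-index}
Let $d\in\{2,3\}$. Let $V_k$ be stationary varifolds in $U$, without junctions, such that $\sup_k\Ind(V_k)<+\infty$. Assume that $V_k$ converges to $V$. Then
\begin{itemize}
\item[{\rm (P)}] every tangent cone of $V$ which is invariant along a subspace of dimension $d-2$ is a sum of planes with integer multiplicities.
\end{itemize}
In particular $V$ has no junction. If $d=2$, every tangent cone of $V$ is a sum of planes and the density of $V$ is an integer everywhere. If $d=3$, then outside a countable set $V$ has a tangent cone which is a sum of planes, and its density is an integer. \hfill $\Box$
\end{Th}

Applied to blow-downs, the theorem shows for instance that a properly immersed minimal surface of $\R^Q$ with finite index and quadratic area growth has only sums of planes as tangent cones at infinity.

The question comes from min-max theory. For surfaces of a fixed topological type, Rivi\`ere's viscosity method \cite{Riv1} gives branched minimal immersions in any codimension. His lower semi-continuity theorem \cite{Riv2}, combined with \cite{PiR} and \cite{Mich}, bounds their Morse index by the number of parameters. This bound does not involve the genus. It is thus natural to ask what it says about the limit when the topology is not controlled.

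In codimension one the answer is known, by the work of Schoen and Simon \cite{SS}, Wickramasekera \cite{Wic} and Sharp \cite{Sha}; see \cite{MX} for immersions. The exclusion of junctions, called the minimum distance theorem in \cite{Wic}, is a main step of that theory. The arguments use the fact that the stability inequality is scalar. In higher codimension, holomorphic curves show that there is neither a pointwise curvature estimate nor a sheeting theorem. Micallef \cite{Mic} proved that complete oriented parabolic stable surfaces of $\R^4$ are holomorphic, but this fails in large codimension \cite{AMP}. We know of no published result which excludes junctions in general codimension.

\begin{Rm}
The statement cannot be improved in the following respects. Without the index bound, non-planar books are limits of smooth minimal surfaces: see the saddle towers \cite{Kar}, or the closed surfaces of $S^4$ in \cite[Proposition 6.6]{KKMS}. Planar books do occur, since two disjoint planes in $\R^{d+2}$ can converge to two planes crossing along $L$. The triple junction is stable, so one must assume that the $V_k$ have no junction. Finally the Harvey--Lawson cone \cite{HL} is a limit of smooth special Lagrangian $3$-folds, so exceptional points occur when $d=3$. \hfill $\Box$
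\end{Rm}

Our second result concerns the Almgren--Pitts theory, with coefficients in $\Z$ or $\Z_2$. In a closed manifold this theory realizes each width by a stationary integral varifold which is {\it almost minimizing in small annuli} (\cite[3.13 and 4.10]{Pit}; see \cite[Theorem 2.2]{GT} for the volume spectrum). The definition is recalled in section \ref{s-main}. In codimension at least two, the regularity of this varifold is an old open problem, and the lack of an analogue of \cite{SS} is singled out in \cite{CZ} as a major obstacle. The available information is essentially that which holds for all stationary integral varifolds, such as \cite{All}, \cite{NV} and, in euclidean space, the recent bound $d-1$ on the dimension of the singular set \cite{OAI}. None of these can exclude junctions.

\begin{Th}
\label{th-minmax}
Let $d\in\{2,3\}$ and let $M^m$ be closed. Let $V$ be a stationary varifold in $M^m$ which is almost minimizing in small annuli, with coefficients in $\Z$ or $\Z_2$. Then $V$ satisfies {\rm (P)} and the other conclusions of theorem \ref{th-index}. \hfill $\Box$
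\end{Th}

Both theorems rest on an inequality. Given a $(d-1)$-dimensional subspace $L$, write
\[
z=(x,y)\in L\times L^\perp\ ,\qquad r=|y|\ ,\qquad Z_\rho=\{|x|<\rho\,,\ |y|<\rho\}\ .
\]
For a plane $S$, let $\xi^T$ and $\xi^\perp$ be the projections of a vector $\xi$ on $S$ and on $S^\perp$. With $(e_j)$ an orthonormal basis of $L$, set
\[
\sigma:=\sum_{j=1}^{d-1}|e_j^\perp|^2\ ,\qquad \gamma:=|y^\perp|^2\ .
\]
Both quantities vanish on every book with axis $L$.

\begin{Th}
\label{th-ineq}
Let $d\in\{2,3\}$. There is a constant $K$ such that every stable stationary varifold $V$ in $Z_4\subset\R^Q$, of finite mass, satisfies
\be
\label{ineq}
\int_{Z_1}\sigma\ dV\le K\int_{Z_4}\big(\gamma+r^2\sigma\big)\ dV\ .
\ee
\hfill $\Box$
\end{Th}

The point is that the weight $r^2$ has disappeared on the left, so the tilt cannot concentrate on the axis. For a saddle tower of small period $\ell$, the left-hand side is of order $\ell$ and the right-hand side is of order $\ell^2$. The destabilizing variation stretches the surface slowly along the axis and dilates it transversally at the same time. Simon \cite{Sim2} obtained an estimate of the same form for stationary varifolds having points of large density all along the axis. Here stability replaces that assumption.

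\begin{Rm}
We do not prove that $V$ is a branched immersion, nor that its singular set is small. The restriction on $d$ is used only in lemma \ref{lm-sign}. For $d\ge4$ the sign in that lemma is lost, and we do not know whether the theorems remain true. \hfill $\Box$
\end{Rm}

Section \ref{s-ineq} contains the proof of theorem \ref{th-ineq}. In section \ref{s-main} we deduce theorems \ref{th-index} and \ref{th-minmax} from two propositions. The first one, proved in section \ref{s-descent}, locates the scale at which a junction is resolved. The second one, proved in section \ref{s-liou}, is a Liouville theorem. Neither uses a graphical approximation, which is why the pages may have any multiplicity. Three technical lemmas are gathered in the appendix. We use freely the monotonicity formula, Allard's compactness theorem and the constancy theorem, for which we refer to \cite{All} and \cite{Sim1}.

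\section{A Proof of Theorem \ref{th-ineq}, the Stability Inequality.}
\label{s-ineq}

For a stationary varifold in an open subset of $\R^Q$ one has (\cite[\S 9]{Sim1})
\[
D^2\mbox{Area}(V)(X)=\int q_S(\nabla X)\ dV\ ,
\]
where, for an orthonormal basis $(\tau_i)$ of $S$,
\[
q_S(A):=\sum_i|(A\tau_i)^\perp|^2+\Big(\sum_i\tau_i\cdot A\tau_i\Big)^2-\sum_{i,j}(\tau_i\cdot A\tau_j)(\tau_j\cdot A\tau_i)\ .
\]
Let $\Pi$ be the projection on $L^\perp$, and let $\Sigma(\xi,\xi')=\xi^\perp\cdot\xi'^\perp$ for $\xi,\xi'\in L$, so that $\sigma=\tr\Sigma$. We call {\it equivariant} a field $X=\xi(x,r^2)+g(x,r^2)\,y$ with $\xi$ valued in $L$. To such a field we associate the field $\tilde X=(\xi,rg)$ on the half-space $L\times\R_+$.

\medskip

\noindent{\bf Proof of theorem \ref{th-ineq}.} Fix a cut-off $\psi(x)$ supported in $|x|<2$ and equal to $1$ for $|x|\le1$. Fix also a cut-off $\chi(r^2)$ supported in $r<2$ and equal to $1$ for $r\le 1$. Let $e\in L$ be a unit vector, let $\kappa\ge1$ and put $c=1/(d-1)$. For $\varphi$ equal to $\psi\cos(\kappa\, e\cdot x)$ or to $\psi\sin(\kappa\, e\cdot x)$, we set
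\[
\la:=c\,\p_e\varphi\ ,\qquad X:=\chi\,(\varphi\, e+\la\, y)\ .
\]
Let $Y$ be the equivariant field such that $\tilde Y=(\dv\tilde X)\,\tilde X-\nabla_{\tilde X}\tilde X$. Then $\dv\tilde Y=(\dv\tilde X)^2-\tr((\nabla\tilde X)^2)$. Stability and stationarity give
\be
\label{start}
0\le\int\big(q_S(\nabla X)-\dv_SY\big)\ dV\ .
\ee
By lemma \ref{lm-equiv} the integrand is $O_\kappa(\sigma+\gamma)$. This is all we need where $r\ge1$.

Where $r<1$ we have $\nabla X=A+y\otimes\nabla\la$ with $A=e\otimes\nabla\varphi+\la\,\Pi$. In $q_S(\nabla X)$, each term which is linear in $y\otimes\nabla\la$ contains a factor $e_j^\perp\cdot y^\perp=-e_j^T\cdot y^T$, and the quadratic term is $\gamma\,|(\nabla\la)^T|^2$. Hence
\[
q_S(\nabla X)=q_S(A)+O_\kappa(\sqrt{\sigma\gamma}+\gamma)\ .
\]
Here $q_S(A)$ is a polynomial in $\Sigma$, quadratic in $(\nabla\varphi,\la)$, with constant term $2\la\,\p_e\varphi$. In the same region $Y=\varphi\la\,e+(\la\,\p_e\varphi-\varphi\,\p_e\la)\,y$. Since $\tr_S\Pi=1+\sigma$,
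\[
\dv_SY=2\la\,\p_e\varphi+(\la\,\p_e\varphi-\varphi\,\p_e\la)\,\sigma-\Sigma(e,\nabla(\varphi\la))+O_\kappa(\sqrt{\sigma\gamma})\ .
\]
The terms $2\la\,\p_e\varphi$ cancel. We now add the contributions of the two choices of $\varphi$. Their gradients are $-\kappa\psi\sin(\kappa e\cdot x)\,e+O(1)$ and $\kappa\psi\cos(\kappa e\cdot x)\,e+O(1)$. The two values of $\varphi\la$ add up to $c\,\psi\,\p_e\psi$, and those of $\la\,\p_e\varphi-\varphi\,\p_e\la$ add up to $2c\,\kappa^2\psi^2+O(\kappa)$. So the sum of the two integrands is
\[
\kappa^2\psi^2\big[q_S(e\otimes e+c\,\Pi)-2c\,(1+\sigma)\big]+O(\kappa\,\sigma)+O_\kappa(\sqrt{\sigma\gamma}+\gamma)\ .
\]
We sum over $e=e_1,\dots,e_{d-1}$. By lemma \ref{lm-sign} the brackets add up to at most $-\sigma/2$. Taking $\kappa$ large in (\ref{start}) and using Young's inequality, we obtain for every $\ep>0$
\be
\label{almost}
\int_{Z_1}\sigma\ dV\le\ep\int_{Z_2}\sigma\ dV+K_\ep\int_{Z_2}(\gamma+r^2\sigma)\ dV\ .
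\ee

The first term on the right is absorbed in the usual way. Let $\mathcal E$ be the integral on the right of (\ref{ineq}). Let $\Phi<+\infty$ be the supremum of $\rho^2\int_{x_0+Z_\rho}\sigma\,dV$ over all $x_0\in L$ and $\rho>0$ with $x_0+Z_{4\rho}\subset Z_4$. The part of $x_0+Z_{2\rho}$ where $r<\rho/2$ is covered by a bounded number of cylinders $x_j+Z_{\rho/2}$ with $|x_j-x_0|<2\rho$, and these are admissible. On the remaining part $\rho^2\sigma\le4r^2\sigma$. The rescaled form of (\ref{almost}) thus gives $\Phi\le K\ep\,\Phi+K_\ep\,\mathcal E$, and we choose $K\ep<1/2$. \hfill $\Box$

\medskip

Let $C$ be a book with axis $L$. We shall write $\delta(z)=\dist(z,\spt C)$, which depends only on $y$. We let $P_i$ be the projection on $(L+\R v_i)^\perp$, and we put $\tau_i^2:=\tr_SP_i=\sigma+|v_i^\perp|^2$. If $V$ is stationary and $\zeta$ is Lipschitz with compact support, the first variation along $\zeta^2P_iz$ gives the Caccioppoli inequality
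\be
\label{cacc}
\int\zeta^2\tau_i^2\ dV\le4\int|\nabla\zeta|^2\,|P_iz|^2\ dV\ .
\ee

\begin{Lm}
\label{lm-height}
If $V$ is stationary and stable in $Z_5$, then $\int_{Z_1}\sigma\,dV\le K_C\int_{Z_5}\delta^2\,dV$. \hfill $\Box$
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-height}.} Let $\zeta_i=(b\,y\cdot v_i-|P_iz|)_+$, with $b>0$ so small that $\delta=|P_iz|$ wherever $\zeta_i>0$. If $|P_iz|\le b\,y\cdot v_i/2$, then $r\le K\zeta_i$ and $\gamma+r^2\sigma\le K(\delta^2+\zeta_i^2\tau_i^2)$. If this holds for no $i$, then $r\le K\delta$. It remains to apply (\ref{cacc}) to $\zeta_i$ times a cut-off, and to use (\ref{ineq}). \hfill $\Box$

\section{A Proof of Theorems \ref{th-index} and \ref{th-minmax}.}
\label{s-main}

We denote by $V_{p,\rho}$ the image of $V$ under $z\mapsto(z-p)/\rho$. Let $\KK$ be the set of the varifolds in $\R^Q$ of the form
\[
\lim_{k\to+\infty}(V_k)_{p_k,r_k}\ ,\qquad r_k\to0\ ,\qquad s_k/r_k\to+\infty\ ,
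\]
where $V_k$ is stationary, stable and without junctions in $M^m\cap B_{s_k}(p_k)$. This set is invariant under translations and dilations, and it is closed by a diagonal argument.

Its elements are stationary and stable in $\R^Q$. Indeed, seen in $\R^Q$, the $V_k$ have uniformly bounded mean curvature, and the rescalings of $M^m$ converge smoothly to an affine subspace. Stability passes to the limit for the fields $X_1$ tangent to this subspace. Adding a normal field $X_2$ increases $q_S(\nabla X_1)$ by $|\nabla_SX_2|^2$.

The next two sections are devoted to the following propositions.

\begin{Prop}
\label{pr-descent}
Assume that $\KK$ contains a non-planar book of order $N$. Then $\KK$ contains a non-planar book $C$ of order $N$ and a varifold $W$, which is not a translate of $C$, such that for some $\nu\in(0,1)$ and some $K$
\be
\label{rate}
\lim_{R\to+\infty}W_{0,R}=C\qquad\mbox{and}\qquad\dist(z,\spt C)\le K\,(1+|z|)^{1-\nu}\quad\mbox{on }\spt W\ .
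\ee
\hfill $\Box$
\end{Prop}

\begin{Prop}
\label{pr-liou}
Let $C$ have the least order among the non-planar books of $\KK$. Then every $W\in\KK$ satisfying (\ref{rate}) is a translate of $C$. \hfill $\Box$
\end{Prop}

Together they show that {\it $\KK$ contains no non-planar book.}

We shall also use the theorem of Allard and Almgren \cite{AA}: a stationary integral $1$-varifold is a locally finite union of geodesic segments with constant multiplicities. We note one consequence. Suppose that the tangent cone at each vertex is a sum of lines. Then the multiplicity is constant along every geodesic, so the varifold is a sum of complete geodesics.

\medskip

\noindent{\bf Proof of theorem \ref{th-index}.} We claim that
\be
\label{claim}
\mbox{no non-planar book is a limit of }V_{p_j,r_j}\mbox{ with }p_j\to p\in U\mbox{ and }r_j\to0\ .
\ee
Otherwise such a book $C_0$ is the limit of $(V_{k(j)})_{p_j,r_j}$ for suitable $k(j)$. Let $I$ bound the indices, and take $I+1$ disjoint balls centered on the axis of $C_0$. Each rescaled varifold is stable in one of these balls, because fields with disjoint supports are orthogonal for the second variation. Along a subsequence the ball is always the same. Dilating slowly enough about its center, we find $C_0\in\KK$, which is impossible.

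Now consider a tangent cone of $V$ of the form $\R^{d-2}\times C'$. The link of $C'$ is a stationary integral $1$-varifold in a sphere. The tangent cones of $\R^{d-2}\times C'$ at the vertices of this link are books, and they are limits as in (\ref{claim}). They are therefore planar, and the link is a sum of great circles. This is (P). When $d=3$, the points at which no tangent cone is invariant along a line form a countable set (see \cite{NV}). \hfill $\Box$

\medskip

We recall the definitions of \cite[Chapter 3]{Pit}. Given a rectifiable chain $T$, a number $\eta>0$ and a set $F$, say that $T'$ is {\it $\eta$-reachable from $T$ in $F$} if there is a finite sequence $T=T^0,\dots,T^n=T'$ such that each $T^i-T$ is a cycle supported in $F$ and
\[
\mathcal F(T^i-T^{i-1})\le\eta\ ,\qquad\mathbf M(T^i)\le\mathbf M(T)+\eta\ .
\]
Here $\mathcal F$ is the flat norm and $\mathbf M$ is the mass. The varifold $V$ is {\it almost minimizing} in an open set $O$ if there are $\ep_j\to0$, $\eta_j>0$ and chains $T_j$ without boundary in $O$, with $|T_j|\to V$ in $O$, such that no chain $\eta_j$-reachable from $T_j$ in $O$ has mass less than $\mathbf M(T_j)-\ep_j$. It is almost minimizing {\it in small annuli} if every point is the center of a ball such that this holds in all the concentric annuli of the ball.

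Let $F\subset O$ be compact, and let $T_j^*$ have the least mass among the chains $\eta_j$-reachable from $T_j$ in $F$. By \cite[3.3, 3.10 and 3.11]{Pit}, $T_j^*$ exists and is locally area minimizing in the interior of $F$. Moreover a limit $V^*$ of the $|T_j^*|$, called a {\it replacement}, is stationary in $O$, agrees with $V$ in $O\setminus F$, and has the same mass as $V$ in $F$.

The varifold $|T_j^*|$ is stable in the interior of $F$. Otherwise a short flow would decrease its mass and give another reachable chain. It also has no junction there, because a minimizing book is the product of its axis with a minimizing one-dimensional cone, and the latter is a line \cite{Fed}.

\medskip

\noindent{\bf Proof of theorem \ref{th-minmax}.} As before, it is enough to prove (\ref{claim}). Assume that $V_{p_k,r_k}$ tends to a non-planar book $C_0$ of order $N$, with $p_k\to p$. After moving the centers along the axis and decreasing the radii, we may assume that $r_k/|p_k-p|\to0$. The ball of center $p_k$ and radius $|p_k-p|/2$ then meets $M^m$ inside an annulus in which $V$ is almost minimizing.

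Let $V_k^*$ be a replacement in $M^m\cap\overline{B_{r_k}(p_k)}$. A subsequence of $(V_k^*)_{p_k,r_k}$ converges to a stationary varifold of $\R^Q$ which agrees with $C_0$ outside $\overline{B_1}$. At a point of the axis outside $\overline{B_1}$ this limit has density $N/2$, which is also its density at infinity. By the monotonicity formula its weight measure is conical about that point, so it equals $\|C_0\|$. Hence in $B_1$ the book $C_0$ is a limit of rescalings of varifolds $|T_j^*|$. Dilating slowly about the origin we get $C_0\in\KK$, a contradiction. \hfill $\Box$

\section{A Proof of Proposition \ref{pr-descent}, the Descent along the Junction.}
\label{s-descent}

We follow the junction to smaller and smaller scales, moving each time to the place where the density ratios are lowest. An inequality of \L ojasiewicz type makes the changes of the cone summable along the way. The use of several centers in the monotonicity formula is familiar from \cite{NV}. Stability plays no role in this section.

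Let $C_0\in\KK$ be a non-planar book of order $N$ with axis $L$. Let $W_k\to C_0$ be rescalings as in the definition of $\KK$. For $\Lambda\le1$, let $\mathcal V(\Lambda)$ be the class of the varifolds in $B_{16}$ such that
\[
\Big|\int\dv_SX\,dV\Big|\le\Lambda\int|X|\,dV\qquad\mbox{and}\qquad\|V\|(B_s(p))\le A_0\,s^d\ \mbox{ whenever }B_s(p)\subset B_{16}\ .
\]
By monotonicity we can fix $A_0$ so that $W_k\in\mathcal V(\Lambda_k)$ with $\Lambda_k\to0$. The constants $K$ of this section depend only on $C_0$ and $A_0$. We put
\[
\dd(V,V'):=\sup\Big\{\int f\,d\|V\|-\int f\,d\|V'\|\ ;\ f\in C^1_c(B_4)\,,\ |\nabla f|\le1\Big\}\ .
\]

Fix a smooth function $\phi$ with $\phi'<0$ on $[0,1)$ and $\phi=0$ on $[1,+\infty)$, normalized by $\int_{\R^d}\phi(|z|^2)\,dz=1$. For $V\in\mathcal V(\Lambda)$ let
\[
\Theta(p,\rho):=e^{\Lambda\rho}\rho^{-d}\int\phi\big(|z-p|^2/\rho^2\big)\ dV\ .
\]
The first variation along $\phi\,(z-p)$ gives $\rho\,\p_\rho\Theta\ge2\rho^{-d-2}\int|\phi'|\,|(z-p)^\perp|^2dV$. In particular
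\be
\label{mono}
\int_{B_{1/2}(p)}|(z-p)^\perp|^2\ dV\le K\,\big[\Theta(p,1)-\Theta(p,1/16)\big]\ .
\ee
For $C_0$ we have $\Theta(p,\rho)\le N/2$, with equality only if $p\in L$. By compactness we can therefore fix $\eta>0$ with the following two properties.
\begin{itemize}
\item[(a)] Let $V\in\mathcal V(\Lambda)$ with $\Lambda\le\eta$ and $\dd(V,C_0)\le\eta$, and let $|x|\le1/8$. Then every maximum point $p=(x,y)$ of $\Theta(\cdot,1/16)$ on the slice $\{x\}\times\overline{B_{1/16}}$ satisfies $|y|\le1/512$ and $|\Theta(p,1/16)-N/2|\le1/4$.
\item[(b)] Let $C+t$ be a translate of a book with $\dd(C+t,C_0)\le\eta$. Then $C$ is non-planar of order $N$, and the axis of $C+t$ meets each of these slices.
\end{itemize}
For (b), observe that if translates of books converge to $C_0$ in $B_4$, then their axes converge to $L$. Otherwise $C_0$ would be a sum of planes near some point of $L$. Observe also that a limit of planar books is planar.

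For a closed cube $I\subset L$ of side $1/16$ containing the origin, we define the {\it mean deficit}
\[
a(V,I):=\frac1{|I|}\int_I\Big(\frac N2-\max_{|y|\le1/16}\Theta((x,y),1)\Big)\ dx\ .
\]

\begin{Lm}
\label{lm-step}
Let $V$ be as in {\rm (a)} and let $I$ be such a cube. There are a subcube $J\subset I$ of side $1/256$ and a point $c=(x_c,y_c)\in B_{1/8}$, with $x_c\in J$, which have the following properties. Put
\[
V':=V_{c,1/16}\in\mathcal V(\Lambda/16)\ ,\qquad I':=16\,(J-x_c)\ ,\qquad w:=a(V',I')-a(V,I)\ .
\]
Then $w\ge0$ and
\be
\label{loj}
|a(V,I)|\le K\,(w+\Lambda)\ .
\ee
For some $(d-1)$-dimensional subspace $L'$, with associated tilt $\sigma'$, we have
\be
\label{sym}
\int_{B_8}|z^\perp|^2\,dV'+\int_{B_{1/4}}\sigma'\,dV\le K\,w\ .
\ee
Moreover
\be
\label{drift}
\dd(V,V')\le K\Big(\Lambda+\sqrt w+\Big(\int_{B_8}|z^\perp|^2\,dV\Big)^{1/2}\Big)\ .
\ee
Finally, $a(V',I')$ is the mean over $x\in J$ of $N/2-\max_{|y|\le1/16}\Theta((x,y),1/16)$. \hfill $\Box$
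\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-step}.} For $x\in I$, let $p(x)\in B_{1/8}$ be a maximum point as in (a), and put
\[
b(x):=\frac N2-\Theta(p(x),1/16)\ ,\qquad\omega(x):=\max_{|y|\le1/16}\Theta((x,y),1)-\Theta(p(x),1/16)\ .
\]
These functions are continuous. Their means over $I$ satisfy $\bar b=a(V,I)+\bar\omega$. By (\ref{mono}),
\be
\label{omega}
\int_{B_{1/2}(p(x))}|(z-p(x))^\perp|^2\ dV\le K\,\omega(x)\ .
\ee

Divide $I$ into $16^{d-1}$ equal cubes. Each of them contains a point where $\omega\le K\bar\omega$. Choose such points $x_0,\dots,x_{d-1}$ in the cubes located at $d$ affinely independent corners of $I$. The vectors $p(x_j)-p(x_0)$ are bounded and uniformly independent, and we let $L'$ be their span. Since $(p(x_j)-p(x_0))^\perp=(z-p(x_0))^\perp-(z-p(x_j))^\perp$, (\ref{omega}) gives
\[
\int_{B_{1/4}}\sigma'\ dV\le K\,\bar\omega\ .
\]
Let $\gamma'$ be the function $\gamma$ associated to the axis $p(x)+L'$. Then $\sqrt{\gamma'}\le|(z-p(x))^\perp|+|z-p(x)|\sqrt{\sigma'}$. We apply lemma \ref{lm-quant}\,(ii) at the point $p(x)$ and at scale $1/16$. By (a), $N/2$ is a half-integer nearest to $\Theta(p(x),1/16)$, so
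\[
|b(x)|\le K\,(\omega(x)+\bar\omega+\Lambda)\ .
\]
Taking means, we find $|a(V,I)|\le K(\bar\omega+\Lambda)$.

Let $J$ be one of the small cubes on which the mean of $b$ is at least $\bar b$. Pick $x_c\in J$ with $\omega(x_c)\le K\bar\omega$, and set $c=p(x_c)$. By (a), the ball of $L^\perp$ with center $y_c$ and radius $1/256$ lies in $B_{1/16}$ and contains the $y$-components of all the $p(x)$. Hence $a(V',I')$ is the mean of $b$ over $J$, and $w\ge\bar\omega\geq0$. This proves (\ref{loj}), (\ref{sym}) and the last assertion.

For (\ref{drift}), let $f$ be as in the definition of $\dd$. The first variation gives, for $\rho\in[1/16,1]$ and $s\in[0,1]$,
\begin{align*}
\frac d{d\rho}\Big[\rho^{-d}\int f(z/\rho)\,dV\Big]&=-\rho^{-d-2}\int\nabla f(z/\rho)\cdot z^\perp\,dV+O(\Lambda)\ ,\\
\frac d{ds}\int f(16(z-sc))\,dV&=-16\int\nabla f(16(z-sc))\cdot c^\perp\,dV+O(\Lambda)\ .
\end{align*}
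The last integrand is supported in $B_{1/2}(c)$, and $c^\perp=z^\perp-(z-c)^\perp$. We conclude by (\ref{omega}) and the Cauchy--Schwarz inequality. \hfill $\Box$

\medskip

\noindent{\bf Proof of proposition \ref{pr-descent}.} Fix $k$ large. Starting from $V^0=W_k$ and from any cube $I^0$ as above, we iterate lemma \ref{lm-step} as long as its hypotheses hold. This gives $V^j=(W_k)_{c_j,16^{-j}}$, numbers $a_j=a(V^j,I^j)$ and increments $w_j=a_{j+1}-a_j\ge0$. Put
\[
\ep_k:=|a_0|+\Lambda_k+\int_{B_8}|z^\perp|^2\,dW_k+\dd(W_k,C_0)^2\ \longrightarrow\ 0\ .
\]
By (\ref{loj}), there is $\theta\in[1/2,1)$, depending only on $K$, such that the positive and negative parts of $a_j$ satisfy
\[
a_j^+\le\theta\,(a_{j+1}^++16^{-j}\Lambda_k)\ ,\qquad a_{j+1}^-\le\theta\,a_j^-+16^{-j}\Lambda_k\ .
\]
Suppose that $V^0,\dots,V^n$ have been constructed and that $a_n\le\ep$. Iterating the first inequality backwards and the second one forwards, we get
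\be
\label{geom}
w_j\le|a_j|+|a_{j+1}|\le K\,\big(\theta^j\ep_k+\theta^{n-j}\ep\big)\qquad\mbox{for }0\le j<n\ .
\ee
Summing (\ref{drift}) and using (\ref{sym}), we obtain $\dd(V^n,C_0)\le K(\sqrt{\ep_k}+\sqrt\ep)$. We fix $\ep>0$ so small that this is at most $\eta$ for $k$ large. The iteration can then be continued as long as $a_n\le\ep$.

We shall use the following remark twice. Consider a sequence of varifolds at $\dd$-distance at most $\eta$ from $C_0$, along which the mean curvature, $\int_{B_8}|z^\perp|^2$ and $\int_{B_{1/4}}\sigma'$ tend to $0$. Any limit is conical in $B_8$ and is invariant near $0$ along a $(d-1)$-dimensional subspace. It thus agrees in $B_4$ with a book, which is non-planar of order $N$ by (b).

Suppose that $a_n\le\ep$ for all $n$. Then $w_n\to0$, and by (\ref{sym}) the remark applies to the $V^n$. The points $c_n$ converge to some $c_\infty$, with $|c_n-c_\infty|\le16^{-n}/7$. So a limit of the $V^n$ is a translate, by a vector of length at most $1/7$, of a tangent cone of $W_k$ at $c_\infty$. As it agrees in $B_4$ with a non-planar book, this tangent cone is that book. This is impossible, since $W_k$ has no junction.

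Hence there is a first $n=n_k$ such that $a_{n+1}>\ep$. We have $n_k\to+\infty$. Indeed, for fixed $j$ and $k\to+\infty$, the maximum points tend to $L$, so by induction $V^j\to C_0$ and $a_j\to0$. After extracting a subsequence, $V^{n_k}$ converges to some $W\in\KK$ with $\dd(W,C_0)\le\eta$. For every $l$, $V^{n_k-l}$ converges to $W^l:=W_{b_l,16^l}$, where $b_0=0$ and $|b_l-b_{l-1}|\le16^l/8$. In the limit, (\ref{geom}) and (\ref{drift}) give
\[
\dd(W^l,W^{l-1})\le K\,\theta^{l/2}\ .
\]
By (\ref{geom}) and (\ref{sym}), the remark applies to the $W^l$. So there is a non-planar book $C\in\KK$ of order $N$ such that $\dd(W^l,C)\le K\theta^{l/2}$.

We now prove (\ref{rate}). A stationary integral varifold has mass at least $s^d/K$ in every ball of radius $s$ centered on its support. Testing with the functions $(s-|\cdot-z|)_+$, we see that every point of $B_2$ lying in one of the sets $\spt W^l$, $\spt C$ is within distance
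\[
K\,\theta^{l/(2d+2)}=:K\,16^{-\nu l}
\]
of the other one. For $l$ large, the part of $b_{l-1}+\spt C$ in $B_{16^{l-1}}(b_{l-1})$ is therefore within $K16^{(1-\nu)l}$ of $b_l+\spt C$.

Let $t'$ denote the component of a vector $t$ orthogonal to the axis of $C$. For $|t|\le2$ one has
\[
|t'|\le K\sup\{\dist(z+t,\spt C)\ ;\ z\in B_1\cap\spt C\}\ .
\]
For small $t'$ this holds because the $v_i$ are not all collinear. For the other $t$ it follows by compactness, since the axis is the singular set of $\spt C$. We deduce that $|b_l'-b'_{l-1}|\le K16^{(1-\nu)l}$, and hence $|b_l'|\le K16^{(1-\nu)l}$. As $|b_l|\le16^l/7$, the distance bound in (\ref{rate}) follows. It also follows that $W_{0,16^l}\to C$ near the origin. Since the blow-downs of $W$ are cones, $W_{0,R}\to C$.

Finally, $a_{n_k+1}>\ep$. By the last assertion of lemma \ref{lm-step}, there is a slice $\{x\}\times\overline{B_{1/16}}$, with $|x|\le1/8$, on which the function $\Theta(\cdot,1/16)$ of $W$ is at most $N/2-\ep$. By (b), $W$ is not a translate of $C$. \hfill $\Box$

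\section{A Proof of Proposition \ref{pr-liou}, the Liouville Theorem.}
\label{s-liou}

Let $C=\sum_iq_i|H_i|$ be as in the proposition, with order $N$ and axis $L$. We use the notation $\delta$, $P_i$, $\tau_i$ of section \ref{s-ineq}, and the letter $t$ always denotes a vector of $L^\perp$. Let $\KK_N$ be the set of those $V\in\KK$ whose mass ratios are at most $N/2$ in every ball. It is compact, it is invariant under translations and dilations, and it contains $W$ by monotonicity.

Since the $v_i$ are not all collinear, $\mathsf P:=\sum_iq_iP_i$ is positive definite on $L^\perp$. Fix $c_0>0$ so small that $\delta(z-t)=|P_i(z-t)|$ for $z\in B_{c_0}(v_i/2)$ and $|t|\le2c_0$. Let $\mathcal B\subset Z_{3/4}$ be the union of these balls. If $V$ is close enough to $C$, then
\be
\label{coer}
|t-t'|^2\le K\int_{\mathcal B}\big(\delta^2(z-t)+\delta^2(z-t')\big)\ dV\qquad\mbox{for }|t|,|t'|\le2c_0\ .
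\ee

The minimality of $N$ is used only in the next lemma.

\begin{Lm}
\label{lm-rigid}
If $V\in\KK_N$ is invariant along $L$ and $V_{0,R}\to C$ as $R\to+\infty$, then $V$ is a translate of $C$. \hfill $\Box$
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-rigid}.} The varifold $V$ is the product of $L$ with a stationary integral $1$-varifold. At each vertex, the tangent cone of $V$ is a book of $\KK$ of order at most $N$. If the order is $N$ at some vertex, then $V$ is a cone about this vertex by monotonicity, and we are done. Otherwise all these books are planar. Then $V$ is a sum of affine planes and $C$ is planar, which is false. \hfill $\Box$

\begin{Lm}
\label{lm-sub}
Let $V_k\in\KK_N$ and $\ep_k\to0$ satisfy $\int_{Z_R}\delta^2\,dV_k\le K_R\,\ep_k^2$ for every $R$. On any compact set disjoint from $L$, and for $k$ large, $V_k$ splits into pieces lying near the different pages. On the $i$-th piece we have $\delta=|u|$, where $u:=P_iz$, and
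\[
\sup|u|\le K\ep_k\ ,\qquad\int\tau_i^2\ dV_k\le K\ep_k^2\ .
\]
For $n=1,2$, every weak limit of $(\delta/\ep_k)^n\|V_k\|$ is carried by $\spt C$ and is a subharmonic distribution in the interior of each page. \hfill $\Box$
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-sub}.} By monotonicity, $\delta\to0$ locally uniformly on $\spt V_k$, which gives the splitting. Convex functions of $u$ are subharmonic on a stationary varifold. The two bounds then follow from the mean value inequality \cite[\S17]{Sim1} and from (\ref{cacc}).

Let $\psi\ge0$ be a test function on the open page, viewed as a function of $(x,y\cdot v_i)$. Let $F$ be a smooth convex function of $u$. The first variation along $F\nabla\psi-\psi\nabla F$ gives $\int F\,\tr_S\nabla^2\psi\,dV_k\ge0$. By approximation this holds for $F=|u|^n$. It remains to observe that $\tr_S\nabla^2\psi=\Delta\psi+O(\tau_i^2)$. \hfill $\Box$

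\medskip

The next lemma will provide the boundary condition on the axis. It says that, above a point where the tilt $\sigma$ does not concentrate, all the sheets are attached to the same translate of $L$. The proof is a scaling argument in the spirit of \cite{Sim3}. We put
\[
H(\rho,t):=\rho^{-d}\int_{t+Z_\rho}\delta^2(z-t)\ dV\ .
\]
For $V\in\KK_N$ one always has $H(\rho,t)\le K\rho^2$.

\begin{Lm}
\label{lm-point}
There are $\ep_1>0$ and $K$ with the following property. Let $V\in\KK_N$ with $\dd(V,C)\le\ep_1$. Let $0<G\le\ep_1$ be such that
\[
\int_{Z_1}\delta^2\ dV\le G\qquad\mbox{and}\qquad\int_{\{|x|<\rho,\ |y|<1\}}\sigma\ dV\le G\,\rho^{d-3/2}\quad\mbox{for all }\rho\le1\ .
\]
Then there is $t$ with $|t|^2\le KG$ and $H(\rho,t)\le KG\,\rho^{1/2}$ for all $\rho\le1/4$. \hfill $\Box$
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-point}.} Put
\[
\Gamma(t):=\max\Big\{|t|^2\,,\ \sup_{\rho\le1/4}\rho^{-1/2}H(\rho,t)\Big\}\ .
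\]
If the lemma is false, there are $V_k\to C$ in $B_4$ and $G_k\to0$ such that $\Gamma_k:=\inf_t\Gamma(t)$ satisfies $G_k/\Gamma_k\to0$. Since $H(\rho,0)\le\min(K\rho^2,G_k\rho^{-d})$, we have $\Gamma_k\to0$. Choose $t_k$ with $\Gamma(t_k)\le2\Gamma_k$, and let $\ell_k:=\Gamma_k^{2/3}$. We shall modify $t_k$ so that $\Gamma(t_k)=o(\Gamma_k)$, which is absurd.

\smallskip

{\it The scale $\ell_k$.} A subsequence of $(V_k)_{t_k,\ell_k}$ converges to some $V_\infty\in\KK_N$. For the rescaled varifolds, the integral of $\sigma$ over $Z_R$ is at most $R^{d-3/2}G_k/\Gamma_k\to0$. Hence $V_\infty$ is invariant along $L$. Moreover $\int_{Z_R}\delta^2\,dV_\infty\le2R^{d+1/2}$, so the blow-downs of $V_\infty$ are supported in $\spt C$.

We check that their multiplicities are the $q_i$. Let $f_i$ be a bump function supported in $B_{c_0}(v_i/2)$, with integral $1$ on $H_i$, and let $m_i(\rho)=\int f_i\,d(V_k)_{t_k,\rho}$. For $R_0\ell_k\le\rho\le1/4$ we have $\rho^{-2}H(\rho,t_k)\le2R_0^{-3/2}$. If $R_0$ is large, compactness and the constancy theorem show that $m_i(\rho)$ is within $1/4$ of an integer for all these $\rho$. Since $m_i$ is continuous and $m_i(1/4)\to q_i$, this integer is $q_i$.

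Thus $(V_\infty)_{0,R}\to C$, and lemma \ref{lm-rigid} gives $V_\infty=C+s$ for some $s\in L^\perp$. We replace $t_k$ by $t_k+\ell_ks$. We now have
\be
\label{recent}
(V_k)_{t_k,\ell_k}\to C\qquad\mbox{and}\qquad\Gamma(t_k)\le K'\,\Gamma_k\ ,
\ee
with $K'$ independent of $k$. To see the last bound, use $H\le K\rho^2$ when $\rho\le(1+|s|)\ell_k$. For larger $\rho$, compare with the former center at radius $2\rho$. When $2\rho>1/4$, that quantity is bounded by $K(G_k+\Gamma_k)$.

\smallskip

{\it The size of $t_k$.} Fix $\rho\le1/4$ and apply (\ref{coer}) at scale $\rho$ with $t'=0$. For $k$ large we get $|t_k|^2\le K(G_k\rho^{-d}+K'\Gamma_k\rho^{1/2})$. Since $\rho$ is arbitrary, $|t_k|^2=o(\Gamma_k)$.

\smallskip

{\it The other scales.} It remains to show that $H(\rho_k,t_k)=o(\Gamma_k\rho_k^{1/2})$ for every sequence $\rho_k\le1/4$, and we may pass to subsequences. If $\rho_k/\ell_k\to0$, this follows from $H\le K\rho^2$. If $\rho_k/\ell_k$ has a finite positive limit, it follows from (\ref{recent}). If $\rho_k$ stays away from $0$, it follows from $H\le K\rho_k^{-d}(G_k+|t_k|^2)$.

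Assume finally that $\rho_k\to0$ and $\rho_k/\ell_k\to+\infty$. Put $U_k=(V_k)_{t_k,\rho_k}$ and $\ep_k^2=\Gamma_k\rho_k^{-3/2}\to0$. For each $R$ and for $k$ large,
\[
\int_{Z_R}\delta^2\,dU_k\le K'\,\ep_k^2\,R^{d+1/2}\ ,\qquad\int_{Z_R}\sigma\,dU_k=o(\ep_k^2)\ .
\]
Let $\mu$ be a weak limit of $\ep_k^{-2}\delta^2\|U_k\|$. Let $e\in L$ and $\psi\in C^1_c(\R^Q)$. Since $\delta$ is a Lipschitz function of $y$ alone, the first variation along $\psi\,\delta^2e$ gives
\[
\Big|\int\delta^2\,\p_e\psi\ dU_k\Big|\le K\int_{\spt\psi}\delta\sqrt\sigma\ dU_k=o(\ep_k^2)\ .
\]
So $\mu=dx\otimes\mu_0$, with $\mu_0(\{|y|<R\})\le KK'R^{3/2}$. In particular $\mu(L)=0$. By lemma \ref{lm-sub}, on each ray $\R_+v_i$ the measure $\mu_0$ has a nonnegative convex density. Its integral over $(0,R)$ is $o(R^2)$ as $R\to+\infty$, so this density is nonincreasing. The same integral is $o(R)$ as $R\to0$, so the density vanishes. Hence $\mu=0$, which is the desired estimate. \hfill $\Box$

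\medskip

\noindent{\bf Proof of proposition \ref{pr-liou}.} We assume that $W$ is not a translate of $C$. We shall blow down $W$ and show that the normalized height tends to zero, against its normalization. The linear problem which appears in the limit is that of \cite{Sim2}.

\smallskip

{\it Step 1. Choice of the scales.} For large $R\in2^{\mathbb N}$ let
\[
h(R)^2:=\min_{|t|\le c_0R}R^{-d}\int_{Z_R}\delta^2(z-t)\ dW\ ,
\]
and let $t_R$ be a minimizer. By (\ref{rate}) and (\ref{coer}),
\[
h(R)+|t_R|\le KR^{1-\nu}\ ,\qquad|t_{2R}-t_R|\le K\,\big(h(R)+h(2R)\big)\ .
\]
If $h$ vanished at arbitrarily large scales, $W$ would be supported in a translate of $\spt C$, and by the constancy theorem it would be a translate of $C$. Hence $h(R)>0$ for $R$ large.

After halving $\nu$, we have $R^{\nu-1}h(R)\to0$. So there are $R_k\to+\infty$ such that $h(R)\le(R/R_k)^{1-\nu}h(R_k)$ for all dyadic $R\ge R_k$. Put
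\[
V_k:=W_{t_{R_k},R_k}\longrightarrow C\ ,\qquad E_k:=h(R_k)/R_k\longrightarrow0\ .
\]
Summing the bounds on $|t_{2R}-t_R|$, we find, for $k$ large and all $s\ge1$,
\be
\label{growth}
\int_{Z_s}\delta^2\,dV_k\le K\,E_k^2\,s^{d+2-2\nu}\ ,\qquad\int_{Z_2}\delta^2(z-t)\,dV_k\ge E_k^2\quad\mbox{for }|t|\le c_0/4\ .
\ee
For $k$ large these properties are preserved, with another $K$, if $V_k$ is translated by a vector of size $O(E_k)$. Stability enters here, through lemma \ref{lm-height}:
\be
\label{tilt}
\int_{Z_s}\sigma\ dV_k\le K_s\,E_k^2\ .
\ee

\smallskip

{\it Step 2. The mean height is constant.} Lemma \ref{lm-sub} applies with $\ep_k=E_k$. We identify each page with the half-space $L\times\R_+$. Along a subsequence, the measures $E_k^{-1}u\,\|V_k\|$ converge on the interior of the $i$-th page to an $L^\perp$-valued function $\bar u_i$. By (\ref{growth}) and the Cauchy--Schwarz inequality, $\int_{\{|x|<s,\,r<s\}}|\bar u_i|^2\le Ks^{d+2-2\nu}$. We claim that $\bar u:=\sum_i\bar u_i$ is constant.

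Let $\Psi(x,r)$ be smooth, with compact support in the closed half-space, and independent of $r$ for $r\le r_0$. We extend it near $\spt V_k$ by $\Psi(x,0)$ where $|y|<r_0$, and by $\Psi(x,y\cdot v_i)$ near the $i$-th page. For every $a\in L^\perp$, stationarity gives
\[
\int(\nabla\Psi)^T\cdot a\ dV_k=0\ .
\]
Let $\ep<r_0/4$. Let $\zeta(r)$ be a cut-off equal to $0$ for $r\le\ep$ and to $1$ for $r\ge2\ep$, extended in the same way.

Where $\zeta\ne1$ we have $\nabla\Psi\in L$, so that $|(\nabla\Psi)^T\cdot a|=|(\nabla\Psi)^\perp\cdot a|\le K\sqrt\sigma$. This region has mass at most $K\ep$. By (\ref{tilt}), the integral of $(1-\zeta)(\nabla\Psi)^T\cdot a$ is therefore at most $K\sqrt\ep\,E_k$, with $K$ independent of $\ep$.

On the $i$-th piece we write $a=P_ia+(a\cdot v_i)\,v_i$. The first variation along $(a\cdot u)\,\zeta\,\nabla\Psi$, together with $\nabla\zeta\cdot\nabla\Psi=0$, gives
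\[
\int\zeta\,(\nabla\Psi)^T\cdot P_ia\ dV_k=-\int(a\cdot u)\,\zeta\,\Delta\Psi\ dV_k+o(E_k)\ .
\]
Next, $\zeta\,(\nabla\Psi)^T\cdot v_i=\p_r\Psi+O(\tau_i^2)$ and $|y|=y\cdot v_i+O(|u|^2)$. Lemma \ref{lm-quant}\,(i), applied to the $i$-th piece, then gives
\[
\int\zeta\,(\nabla\Psi)^T\cdot v_i\ dV_k=q_i\int_{L\times\R_+}\p_r\Psi+O(E_k^2)\ .
\]
After multiplying by $a\cdot v_i$ and summing over $i$, the main terms cancel because $\sum_iq_iv_i=0$. We divide by $E_k$, let $k\to+\infty$, and then let $\ep\to0$. This gives
\[
\int_{L\times\R_+}\bar u\ \Delta\Psi=0\ .
\]
Every even test function on $\R^d$ is a limit in $W^{2,2}$ of even extensions of such $\Psi$. So the even extension of $\bar u$ is harmonic in $\R^d$. Its growth is sublinear, hence it is constant.

Translating $V_k$ by $-E_k\mathsf P^{-1}\bar u$, we assume from now on that $\bar u=0$.

\smallskip

{\it Step 3. Behavior near the axis.} For $x_0\in L$ let
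\[
G_k(x_0):=E_k^2+\int_{x_0+Z_1}\delta^2\,dV_k+\sup_{\rho\le1}\ \rho^{3/2-d}\int_{\{|x-x_0|<\rho,\ |y|<1\}}\sigma\ dV_k\ .
\]
We bound the supremum by a sum over dyadic $\rho$ and use Fubini's theorem, (\ref{growth}) and (\ref{tilt}). Since $\sum_j2^{-j/2}<+\infty$, we obtain
\be
\label{maxi}
\int_{|x_0|<s+1}G_k(x_0)\ dx_0\le K_s\,E_k^2\ .
\ee
Fix $s\ge1$ and $\rho\le1/4$. Call $x_0$, with $|x_0|<s+1$, {\it good} if $G_k(x_0)\le c_1\rho^2$, where $c_1>0$ is a small constant depending only on $C$. At a good point, and for $k$ large, lemma \ref{lm-point} applies to $V_k-x_0$. It gives $t=t_k(x_0)$ with $|t|\le K\sqrt{c_1}\,\rho\le\rho/4$.

First we have
\[
\int_{\{|x-x_0|<\rho,\ |y|<\rho/2\}}\delta^2\ dV_k\le K\,\rho^d\,G_k(x_0)\ .
\]
At a good point this follows from lemma \ref{lm-point}. At the other points it follows from the trivial bound $K\rho^{d+2}$. Integrating in $x_0$, we get
\be
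\label{tube}
\limsup_{k\to+\infty}\ E_k^{-2}\int_{\{|x|<s,\ |y|<\rho/2\}}\delta^2\ dV_k\le K_s\,\rho\ .
\ee

We now improve this estimate away from the axis. Let $f\ge0$ be a smooth function supported in $\{|x|<1,\ 1/8<r<3/4\}$ and equal to $1$ on $\{|x|\le1/2,\ 1/4\le r\le1/2\}$. Put $f_{x_0}(z)=f((x-x_0)/\rho,|y|/\rho)$. If $c_1$ is small, $x_0$ is good and $k$ is large, then $\delta(z-t)=|u-P_it|$ on the $i$-th piece in the support of $f_{x_0}$. Lemma \ref{lm-point} gives
\be
\label{good}
\int f_{x_0}\,|u-P_it|^2\ dV_k\le K\,G_k(x_0)\,\rho^{d+1/2}\ .
\ee
Here and in the next line, $i$ denotes the index of the piece containing $z$. Uniformly in $|x_0|<s+1$ we have
\[
\int f_{x_0}\,P_i\ dV_k\longrightarrow\rho^d\Big(\int f\Big)\,\mathsf P\ ,\qquad\int f_{x_0}\,u\ dV_k=o(E_k)\ ,
\]
the latter because $\bar u=0$. With (\ref{good}) and the Cauchy--Schwarz inequality, this yields $|t|^2\le KG_k(x_0)\rho^{1/2}+o(E_k^2)$. Hence at the good points
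\[
\int f_{x_0}\,\delta^2\ dV_k\le K\,G_k(x_0)\,\rho^{d+1/2}+o(E_k^2)\ .
\]
By (\ref{maxi}), the other points form a set whose measure tends to $0$, and there the left-hand side is at most $K_sE_k^2$. Integrating in $x_0$, we get
\be
\label{shell}
\limsup_{k\to+\infty}\ E_k^{-2}\int_{\{|x|<s,\ \rho/4\le|y|\le\rho/2\}}\delta^2\ dV_k\le K_s\,\rho^{3/2}\ .
\ee

\smallskip

{\it Step 4. Conclusion.} Let $\mu$ be the restriction to one open page of a weak limit of $E_k^{-1}\delta\,\|V_k\|$. It is subharmonic by lemma \ref{lm-sub}. By (\ref{shell}), (\ref{growth}) and the Cauchy--Schwarz inequality,
\[
\mu\big(\{|x|<s,\ \rho/4<r<\rho/2\}\big)\le K_s\,\rho^{5/4}\ ,\qquad\mu\big(\{|x|<s,\ r<s\}\big)\le K\,s^{d+1-\nu}\ .
\]
Let $g\ge0$ belong to $C^\infty_c(\R^d)$. Multiply $rg$ by a cut-off which passes from $0$ to $1$ as $r$ goes from $\rho/4$ to $\rho/2$. The extra terms in the Laplacian are $O(1/\rho)$. Letting $\rho\to0$, the first bound gives $\int\Delta(rg)\,d\mu\ge0$.

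Take for $g$ the function $g_0=(1+|x|^2+r^2)^{-d/2}$, cut off at radius $s$. By the second bound, the error due to this cut-off is $O(s^{-\nu})$. Since
\[
\Delta(r\,g_0)=-d\,(d+2)\ r\,(1+|x|^2+r^2)^{-d/2-2}<0\ ,
\]
we conclude that $\mu=0$.

This holds on every page. Since $\delta\le KE_k$ on compact sets disjoint from $L$, the integral of $\delta^2$ over such sets is $o(E_k^2)$. Together with (\ref{tube}), this gives $\int_{Z_2}\delta^2\,dV_k=o(E_k^2)$. This contradicts the lower bound in (\ref{growth}), and the proposition is proved. \hfill $\Box$

\appendix
\section{Appendix}

\begin{Lm}
\label{lm-equiv}
Let $X=\xi(x,r^2)+g(x,r^2)\,y$ be an equivariant field. On bounded sets,
\[
\dv_SX=\dv\tilde X+O(\sigma+\gamma)\ ,\qquad q_S(\nabla X)=(\dv\tilde X)^2-\tr\big((\nabla\tilde X)^2\big)+O(\sigma+\gamma)\ .
\]
In the first formula the constant is bounded by a multiple of the $C^1$ norm of $(\xi,g)$. \hfill $\Box$
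\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-equiv}.} We have $\nabla X=g\,\mathrm{Id}+B$, where $B$ is a combination of the tensors $a\otimes b$ with $a,b\in\{e_1,\dots,e_{d-1},y\}$, with coefficients smooth in $(x,r^2)$. From the definition of $q_S$,
\be
\label{shift}
q_S(g\,\mathrm{Id}+B)=q_S(B)+2(d-1)\,g\,\tr_SB+d\,(d-1)\,g^2\ .
\ee
For $B=\sum_ja_j\otimes b_j$ we have $\tr_SB=\sum_ja_j^T\cdot b_j^T$ and
\[
q_S(B)=\sum_{j,l}\Big[(a_j^\perp\cdot a_l^\perp)(b_j^T\cdot b_l^T)+(a_j^T\cdot b_j^T)(a_l^T\cdot b_l^T)-(a_j^T\cdot b_l^T)(a_l^T\cdot b_j^T)\Big]\ .
\]
Since $a^T\cdot b^T=a\cdot b-a^\perp\cdot b^\perp$, both left-hand sides in the lemma depend on $S$ only as polynomials in the products $a^\perp\cdot b^\perp$. These products are $O(\sigma+\gamma)$. They all vanish for $S=L+\R y$, and for this plane both formulas are exact. \hfill $\Box$

\begin{Lm}
\label{lm-sign}
Let $d\in\{2,3\}$ and $c=1/(d-1)$. For every plane $S$,
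\[
\sum_{j=1}^{d-1}\big[q_S(e_j\otimes e_j+c\,\Pi)-2c\,(1+\sigma)\big]\le-\frac\sigma2\ .
\]
\hfill $\Box$
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-sign}.} If $d=2$, then $e_1\otimes e_1+\Pi=\mathrm{Id}$ and $q_S(\mathrm{Id})=2$, so the sum equals $-2\sigma$.

Let $d=3$. Write $e_1\otimes e_1+\frac12\Pi=\frac12\mathrm{Id}+B$, where $B$ vanishes on $L^\perp$. In the basis $(e_1,e_2)$ of $L$,
\[
B=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix}\ ,\qquad\Sigma=\begin{pmatrix}\alpha&\beta\\\beta&\alpha'\end{pmatrix}\ ,\qquad\sigma=\alpha+\alpha'\ .
\]
With $\Sigma'=\mathrm{Id}_L-\Sigma$, we have $\tr_SB=\tr(B\Sigma')=(\alpha'-\alpha)/2$ and
\[
q_S(B)=\tr(B\Sigma B\Sigma')+(\tr B\Sigma')^2-\tr(B\Sigma'B\Sigma')=-\frac12+\frac{3\sigma}4-\frac{\sigma^2}4+\beta^2\ .
\]
By (\ref{shift}), the first term of the sum is $-\sigma/4-\sigma^2/4+\beta^2+(\alpha'-\alpha)$. The second term is obtained by exchanging $\alpha$ and $\alpha'$. So the sum is $-\sigma/2-\sigma^2/2+2\beta^2$, and $\beta^2\le\alpha\alpha'\le\sigma^2/4$. \hfill $\Box$

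\medskip

The last lemma is a variant of Allard's strong constancy lemma \cite{All2}. It says that the mass of a varifold is quantized, up to an error which is quadratic in its deviation from a book. Let $\pi(z)=(x,|y|)$.

\begin{Lm}
\label{lm-quant}
Let $V$ be a varifold of mass at most $A_1$ such that $|\int\dv_SX\,dV|\le\Lambda\int|X|\,dV$, with $\Lambda\le1$. Put $D:=\Lambda+\int(\sigma+\gamma)\,dV$.
\begin{itemize}
\item[{\rm (i)}] Let $\Omega$ be a convex open set, relatively compact in the open half-space, and suppose that $V$ is defined in $\pi^{-1}(\Omega)$. For every $\psi\in C_c^\infty(\Omega)$,
\[
\dist\Big(\int\psi\circ\pi\ dV\,,\ \Z\int_\Omega\psi\Big)\le K(\psi,\Omega,A_1)\,D\ .
\]
\item[{\rm (ii)}] If $V$ is defined in $B_2$, then $\dist\big(\Theta(0,1),\frac12\Z\big)\le K(A_1)\,D$. \hfill $\Box$
\end{itemize}
\end{Lm}
\noindent{\bf Proof of lemma \ref{lm-quant}.} (i) The Jacobian $J$ of $\pi$ on $S$ satisfies $|J-1|\le K(\sigma+\gamma)$. By the area formula, $\pi_\#(J\|V\|)=n\,dx\,dr$ for some integer valued function $n\in L^1(\Omega)$. So it is enough to estimate $\int n\,\psi$.

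Every $\xi\in C_c^\infty(\Omega,\R^d)$ is of the form $\tilde X$, and lemma \ref{lm-equiv} gives $|\int n\,\dv\xi|\le KD\,\|\xi\|_{C^1}$. This has two consequences. First, test functions with zero mean are divergences of compactly supported fields. So there is a number $n_0$ such that
\[
\int n\,\psi=n_0\int\psi+O(D)\ ,
\]
uniformly for $\psi$ bounded in $C^2$ with support in a fixed compact set. Second, by the Hahn--Banach theorem, $\p_in=\sum_j\p_j\mu_{ij}+\mu_i$ for some measures on $\Omega$ of total mass at most $KD$.

Let $v$ be the Newtonian potential of $\sum\p_i\p_j\mu_{ij}+\sum\p_i\mu_i$. Then $n-v$ is harmonic in $\Omega$. Fix a ball $B$ whose double is relatively compact in $\Omega$, and a radial mollifier $\varrho$ with the same radius as $B$. On $B$ we have $n*\varrho=n_0+O(D)$ and $v*\varrho=O(D)$. By the mean value property, $n-v=n_0+O(D)$ on $B$.

Let $v_\ep$ and $n_\ep$ be mollifications at a small scale $\ep$. We use the weak $(1,1)$ inequality of Calder\'on and Zygmund for the terms $\mu_{ij}$, and the local integrability of the kernel for the terms $\mu_i$. They show that $|v_\ep|\le KD$ on at least half of $B$, with $K$ independent of $\ep$. Since $n_\ep\to n$ in $L^1(B)$, we get $|n-n_0|\le KD$ on a set of positive measure. Hence $\dist(n_0,\Z)\le KD$, which proves (i).

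(ii) Let $f(x,r)=\phi(|x|^2+r^2)$. Let $\psi(x,r)=\varrho_1(r)\int_0^\infty f(x,s)\,ds$, where $\varrho_1\in C_c^\infty(1/2,1)$ has integral $1$. The function
\[
g=r^{-1}\int_0^r(f-\psi)\,ds
\]
is smooth in $(x,r^2)$ and is supported in $\overline{Z_1}$. The field $X=g\,y$ satisfies $\dv\tilde X=f-\psi$. By lemma \ref{lm-equiv}, $\int(f-\psi)\circ\pi\,dV=O(D)$. Since $\int\psi=\int f=1/2$ on the half-space, (ii) follows from (i). \hfill $\Box$

\end{document}
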